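\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title[The Gauss-Bonnet inequality for slicings]{The Gauss-Bonnet inequality for slicings and Gromov's waist conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $M$ be a closed orientable Riemannian manifold of dimension $n\le 6$ with positive scalar curvature. We prove that its mod $2$ fundamental class can be sliced over a polyhedron of dimension $n-2$ so that the integral of the scalar curvature over every slice is bounded by a dimensional constant. Nothing is assumed about the topology or the Ricci curvature. In particular Gromov's waist conjecture, with a parameter space that is allowed to branch, holds in these dimensions.
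\end{abstract}
\maketitle

\section{Introduction}
\subsection{Gauss-Bonnet inequality and waist}
By the Gauss-Bonnet formula, the total scalar curvature of a closed connected surface is at most $8\pi$. One expects a trace of this fact in every dimension: positive scalar curvature should force topologically significant surfaces of small area.

One way to be significant is to be a non-contractible sphere. Bray, Brendle and Neves \cite{BBN} found the sharp area bound for such spheres in dimension three. Building on the work of Chodosh and Li \cite{CL}, Zhu \cite{Zhu22} proved that the infimum of $\int R(g)$ over non-contractible spheres is at most $8\pi$ when $n\le5$ and the universal covering has no homology above degree two. As he observed, the products $\mathbf S^2(1)\times\mathbf S^3(\epsilon)$ show that some topological hypothesis is needed. A statement valid for all manifolds should instead concern families of surfaces.

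\begin{definition}\label{Def: slicing}
A \emph{slicing} of a closed connected $n$-manifold $M$ consists of finite polyhedra $Y$ and $Q$ with $\dim Q\le n-2$, a piecewise linear map $Y\to Q$ whose fibers $Y_x$ have dimension at most two, and a Lipschitz map $Y\to M$ which is surjective on $H_n(\,\cdot\,;\mathbf Z_2)$. The $Y_x$ are the \emph{slices}. Areas and integrals over them are computed in $M$, with multiplicity.
\end{definition}

\begin{conjecture}[Gromov {\cite[Conjecture $\mathrm A_{++}$]{Gro}}]\label{Conj}
Every closed $n$-manifold with $R(g)\ge n(n-1)$ has a slicing whose slices have area at most $C(n)$.
\end{conjecture}

Gromov takes $Y$ and $Q$ to be pseudomanifolds. We allow branching, as is customary in dimension three. There Liokumovich and Maximo \cite{LM}, extending work of Marques and Neves \cite{MN}, obtained the area bound for maps to graphs. They also noted that it fails for real functions on connected sums of spheres along large trees or expanders.

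Gromov calls this conjecture the most attractive and least tenable of a group which includes the filling radius and Urysohn width conjectures. A proof of those two, and hence of the aspherical conjecture, was recently given in \cite{OAI}. It controls the diameters of fibers, but not their areas. For $n\ge4$ the area bounds known to us concern single surfaces or stable homology classes and require topological hypotheses; see \cite{Zhu22,Str,CHZ}. Our main result is the following.

\begin{theorem}\label{Thm: main}
Let $3\le n\le 6$. Every closed connected orientable Riemannian manifold $(M^n,g)$ with positive scalar curvature has a slicing such that
$$\int_{Y_x}R(g)\,\mathrm d\mathcal H^2_g\le C(n)\qquad\text{for every }x\in Q.$$
\end{theorem}

\begin{corollary}\label{Cor: waist}
If moreover $R(g)\ge\sigma_0>0$, then every slice has area at most $C(n)/\sigma_0$. Thus Conjecture \ref{Conj} holds for orientable manifolds of dimension at most six.
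\end{corollary}

We do not obtain a sharp constant, nor that $Y$ can be taken to be $M$ itself. The restriction $n\le6$ comes from the regularity of $\mu$-bubbles in dimension $n+1$, used in Lemma \ref{Lem: cutting}.

The proof cuts a cylinder $M\times[t_0,t_1]$ into cells. At one end the cells are tiny. At the other end, where the positivity of $R(g)$ is used, there is a single cell. The slices come from the $2$-skeleta of the cells, much as sweepouts by graphs are obtained from fillings by Nabutovsky, Rotman and Sabourau \cite{NRS}. There are three steps.

First, we enlarge the metric until it almost minimizes a functional of Yamabe type. As in the deformation argument of Kazdan and Warner \cite{KW}, a true minimizer would have a lower Ricci bound. We show that almost minimizers retain enough of this bound for gradient estimates in the manner of Cheng and Yau \cite{CY} and for a Bishop inequality. This gives a cover whose members each carry a bounded amount of negative scalar curvature.

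Second, we replace the walls by $\mu$-bubbles and apply the Gauss-Bonnet formula to the $2$-strata. A cell may still meet arbitrarily many spheres. The third step is a selection argument which shows that each slice needs only boundedly many of them.

The stretching of a metric along a graph goes back to Schoen and Yau \cite{SY}. Iterated stretchings, and the insertion and collapse of cylinders along successive walls, are also central in \cite{OAI}. No result of that paper is used here.

Section 2 contains the first two steps. Section 3 contains the selection argument and the proof of Theorem \ref{Thm: main}.

\section{Preparations}
Put $m=n+1$, $N=m+2$ and $W=M\times\mathbf S^1$, with projection $\pi:W\to M$. From now on lengths and areas in $M$ refer to $g_M=R(g)g/(2n)$, and $q=\pi^*g_M$. It suffices to find a slicing of bounded $g_M$-area. Unless stated otherwise, the positive constants $c,C,\alpha$ depend only on $n$.

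\subsection{Stretching formula}
For a metric $\hat g$ and a function $f$ on $W$ let
$$R_f=R+2\Delta f-|\nabla f|^2,\qquad \mathrm d\mu=e^{-f}\mathrm dv.$$
Until Section \ref{Sec: cut}, $\Div$ is the divergence with respect to $\mu$, and $\Delta_\mu=\Div\nabla$. Suppose a hypersurface $\Sigma$ moves with velocity $v\nu$, where $\nu$ is the unit normal and $v>0$. Let $A$ be its second fundamental form and $H_f=\tr A-\partial_\nu f$. The Gauss equation and the variation formula for the mean curvature give
\begin{equation}\label{Eq: leaf}
R_f=R^\Sigma_{f-\log v}-|\nabla^T\log v|^2-|A|^2-H_f^2-2\partial_\nu H_f .
\end{equation}
For a function $u$ we always write
$$X=\frac{\nabla u}{\sqrt{1+|\nabla u|^2}},\qquad s=|X|^2,\qquad H=\Div X,\qquad A_0=\partial_\nu\sqrt s,$$
where $\nu$ and $A$ refer to the level sets of $u$.

\begin{lemma}[Stretching lemma]\label{Lem: stretch}
Let $\chi=\chi(s,u)\in[0,1]$ satisfy $\chi_s\ge0$. Put $\hat g'^{-1}=\hat g^{-1}-\chi X\otimes X$, $b=-\frac12\log(1-\chi s)$ and $f'=f+b$. Then $\mu'=\mu$ and
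$$R'_{f'}-R_f\ge\Div\big((\chi H+X\chi)X\big)+\chi\big(s|A|^2+A_0^2+XH\big)+\tfrac12\nabla s\cdot\nabla\chi-|\nabla b|^2 .$$
If $\chi=1$, then $\hat g'=\hat g+\mathrm du^2$ and $R'_{f'}\ge R_f+H^2+2XH$.
\end{lemma}
\begin{proof}
By continuity we may work where $y=\sqrt{\chi s}>0$. The change multiplies $v=1/|\nabla u|$ by $e^b$, multiplies $\nu$ and $A$ by $e^{-b}$, and preserves $f-\log v$. The expression
$$D(z)=(\Div z\nu)^2+2z\,\partial_\nu(\Div z\nu)+(\partial_\nu z)^2$$
is linear in $z^2$, and $y^2+e^{-2b}=1$. So \eqref{Eq: leaf} gives
$$R'_{f'}-R_f\ge y^2|A|^2+D(y)+2\nabla^Tb\cdot\nabla^T\log|\nabla u|-|\nabla^Tb|^2.$$
Expanding, we find
$$D(y)=\Div\big((\chi H+X\chi)X\big)+\chi(A_0^2+XH)+\tfrac12\partial_\nu s\,\partial_\nu\chi.$$
Since $\nabla\log|\nabla u|=\nabla s/(2s(1-s))$ and $\nabla^T\chi=\chi_s\nabla^Ts$, the third term is at least $\frac12\nabla^Ts\cdot\nabla^T\chi$. For $\chi=1$ we have $D(y)\ge H^2+2XH$ and $\nabla b=s\nabla\log|\nabla u|$, which gives the last assertion.
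\end{proof}

We shall solve equations $H=\Lambda s+B(x,u)$ on $W$ with $B_u>0$. In each case there are evident upper and lower barriers. At a maximum of $s$ the Bochner formula gives $(\mathrm{Ric}+\nabla^2f)(X,X)+B_uXu+X\cdot\nabla_xB\le0$, which bounds $|\nabla u|$. Hence a classical solution exists by the continuity method. No uniformity of this bound is needed.

\subsection{Almost minimizing metrics}
Let $\beta=m/(m+1)$, $a=4/\beta$ and $p=2N/m$. Fix a smooth convex function $\Psi$ which vanishes on $[0,1]$ and has $\Psi'=1$ on $[2,\infty)$. Let $\Theta(z)$ be either $z$ or $z-\epsilon_0\Psi(z)$, where $\epsilon_0=\epsilon_0(n)$ is small. Then
\begin{equation}\label{Eq: convex}
\Theta(\psi^pz)-\Theta(z)\ge\tfrac p2\Theta'(z)z(\psi^2-1)+cz(\psi^{p/2}-1)^2\qquad(\psi,z\ge0),
\end{equation}
because the second derivative of the left side in $\psi^2$ is at least half of its value for $\Theta(z)=z$. Given a smooth positive measure $\mathfrak m$ and a metric $\gamma$ on $W$, define
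$$J_\gamma(\phi)=-\int\big(a|\nabla\phi|^2+(R_\gamma-\tr_\gamma q-1)\phi^2\big)\mathrm dv_\gamma-\int\Theta\Big(\frac{\phi^p\,\mathrm dv_\gamma}{\mathrm d\mathfrak m}\Big)\mathrm d\mathfrak m$$
and $\mathcal E(\gamma)=\max_{\phi\ge0}J_\gamma(\phi)$. The exponent $p$ is subcritical, so the maximum exists. If it is positive, the maximizer is smooth and positive.

For a triple $(\hat g,f,w)$ put $\gamma=e^{-2w}\hat g$, $b=f+2w$, $F=f-(m-1)w$ and
$$\mathcal S=R_f-2|\nabla w|^2-\tr_{\hat g}q-e^{-2w}.$$
The conformal change formulas give
\begin{equation}\label{Eq: conformal}
R_\gamma+2\Delta_\gamma F-\beta|\nabla F|_\gamma^2-\tr_\gamma q-1=e^{2w}\Big(\mathcal S+\frac{|\nabla b|^2}{m+1}\Big).
\end{equation}
Writing a positive maximizer as $\phi=e^{mw/2}$, we attach to $\gamma$ the triple $\hat g=e^{2w}\gamma$, $f=-2w$, $w$, and we set $\theta=e^{2w}$. Then $\mathrm d\mu=\phi^p\mathrm dv_\gamma=\theta^{N/2}\mathrm dv_\gamma$. The Euler-Lagrange equation reads
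$$\mathcal S=-\kappa,\qquad \kappa=\tfrac p2\Theta'\in[1,2],$$
and it implies $\mu(W)\le C\mathcal E(\gamma)$. Gradients and integrals below refer to $\hat g$ and $\mu$. By \eqref{Eq: convex},
\begin{equation}\label{Eq: concave}
J_\gamma(\phi\psi)\le\mathcal E(\gamma)-c\int(\psi^{p/2}-1)^2 .
\end{equation}

\begin{lemma}\label{Lem: variation}
Suppose $\mathcal E(\gamma)>0$ and $\mathcal E(\gamma')\ge\mathcal E(\gamma)-\delta$ for all $\gamma'\ge\gamma$. Let $(\hat g',f',w')$ satisfy $\mu'=\mu$, $\hat g\le\hat g'\le2\hat g$, $w'\le w$ and $|b|\le1$, where $b=f'+2w'$. Then some $\zeta\ge0$ satisfies
$$c\|\zeta-1\|_{H^1}^2+\int\zeta^2\Big(\mathcal S'-\mathcal S-\frac{2\kappa b}N-Cb^2-C|\nabla b|^2\Big)\le\delta .$$
\end{lemma}
\begin{proof}
Write the maximizer for $\gamma'=e^{-2w'}\hat g'$ as $e^{-\beta F'/2}\psi$, and put $\zeta=\psi e^{b/(2m+2)}$. By \eqref{Eq: conformal} and integration by parts, the first integral in $J_{\gamma'}$ is at least $\int(c|\nabla\psi|^2+\mathcal S'\zeta^2)$. The measure in the second integral is $(\zeta e^{-b/N})^p\mu$. So \eqref{Eq: convex} gives
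$$\int c|\nabla\psi|^2+c(\zeta e^{-b/N}-1)^2+\zeta^2\big(\mathcal S'-\mathcal S-\kappa(1-e^{-2b/N})\big)\le\delta,$$
and the assertion follows.
\end{proof}

\subsection{The limit of a minimizing sequence}
Let $\gamma_j$ be a minimizing sequence for $\mathcal E$ among the metrics above a fixed metric. Assume $\mathcal E(\gamma_j)>0$, and let $\varepsilon_j^2\to0$ be positive upper bounds for the errors. We usually omit the index $j$. Constants $C'$ may depend on everything except $j$.

Limits in $j$ are taken along a fixed free ultrafilter. Let $(\mathcal W,\mu)$ be the ultraproduct of the spaces $(W,\mu_j)$ with its Loeb measure \cite{Loeb}. A sequence of Borel functions defines a measurable function on $\mathcal W$, and the integrals converge if the sequence is uniformly integrable.

A sequence $\omega\ge0$ is \emph{tame} if $\int\omega^2\psi^2\le C'\|\psi\|_{H^1}^2$ for all $\psi$. For example, bounded functions with bounded $\Delta_\mu$ have tame gradient. A sequence of sets is \emph{negligible} if there are functions $0\le\tau\le1$ vanishing on it with $\|1-\tau\|_{H^1}\to0$.

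Let $\mathcal L$ consist of the limits of bounded sequences $\varphi$ with $|\nabla\varphi|\le1+\omega$ and $\|\omega\|_{L^2}\to0$. It is closed under maxima, $1$-Lipschitz compositions and, by a diagonal argument, bounded limits. It contains the limits of bounded sequences with gradient at most $1$ off a negligible set.

The error $\omega$ can always be chosen tame. Indeed, take $\omega$ smooth and solve $(1+\omega^2-\Delta_\mu)\tau=1$. Then $0<\tau\le1$, $\|1-\tau\|_{H^1}\to0$ and
\begin{equation}\label{Eq: tame}
\tfrac12\Delta_\mu\tau^2\ge|\nabla\tau|^2+\omega^2\tau^2-1 .
\end{equation}
So $\tau\varphi$ has the tame error $\tau\omega+C'|\nabla\tau|$.

Let $\chi(s,u)\ge0$ be bounded, with $\chi_s\ge0$, and suppose $H$ is bounded. Apply Lemmas \ref{Lem: stretch} and \ref{Lem: variation} to $\varepsilon\chi$ with $w'=w$, and divide by $\varepsilon$. This gives our substitute for the Bochner inequality:
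\begin{multline}\label{Eq: Bochner}
\frac c\varepsilon\|\zeta-1\|_{H^1}^2+\int\zeta^2\Big(\chi(\mathcal A+XH-Cs)+\frac12\nabla s\cdot\nabla\chi\Big)\\
\le \varepsilon+C'\varepsilon\int\zeta^2\big(1+|\nabla\chi|^2+\chi^2|\nabla s|^2\big).
\end{multline}
Here $\mathcal A=s|A|^2+A_0^2+2(Xw)^2$. Since $H=\sqrt s\tr A+A_0+2Xw$, we have $\mathcal A\ge H^2/N$.

In every application the right side is absorbed by $\chi_s|\nabla s|^2$ up to $o(1)$. The first term allows us to integrate bounded expressions by parts as if $\zeta$ were constant. It also allows us to discard $\int\zeta^2\omega$ for a tame error $\omega$, as well as bounded terms that tend to zero in measure.

\begin{lemma}\label{Lem: resolvent}
Let $\mathsf R_t=(1-t^2\Delta_\mu)^{-1}$ for $0<t\le1$. If $0\le\varphi\le1$, then $(|\nabla\mathsf R_t\varphi|-C/t)_+\to0$ in $L^2$.
\end{lemma}
\begin{proof}
Add $1$ to $\varphi$, which we may take smooth. For large $\Lambda$ solve
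$$H=\Lambda s+\frac{B}{\Lambda t^2},\qquad B=\varphi e^{\Lambda u}-1.$$
By the maximum principle $v=e^{-\Lambda u}\in[1,2]$, so $|B|\le1$. Put $S=\Lambda^2t^2s$ and $\tilde X=\Lambda t^2X$. Then $\Div\tilde X=S+B$ and $|\tilde X|=t\sqrt S$. Take $\chi=S^P$ in \eqref{Eq: Bochner} with $P\ge8N$, and integrate $S^P\tilde XS$ by parts. We get
\begin{equation}\label{Eq: LP}
\int\zeta^2\Big(cS^{P+2}-CS^P+\frac P3t^2S^{P-1}|\nabla S|^2+S^P\tilde XB\Big)\le o(1),
\end{equation}
with $c,C$ independent of $P$. Integrating the last term by parts gives
\begin{equation}\label{Eq: LP2}
\lim\int\zeta^2\big(S^{P+2}+t^2S^{P-1}|\nabla S|^2\big)\le C(P)\mu(\mathcal W).
\end{equation}
Let $\tau=\min(1,2\zeta)\vartheta(s)$, where $\vartheta$ cuts off between $1/4$ and $1/2$, and put $\Xi=-\Lambda\tau vX$. By \eqref{Eq: LP2}, $\lim\|1-\tau\|_{H^1}=O(\Lambda^{-P})$. Moreover
\begin{align*}
\nabla(\tau v)-\Xi&=v\nabla\tau+O(\Lambda s^{3/2}),\\
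t^2\Div\Xi&=\tau(v-\varphi)+O(\Lambda^2s^2+\Lambda|\nabla\tau|).
\end{align*}
The energy estimate therefore shows $\lim_j\|\tau v-\mathsf R_t\varphi\|_{H^1}\to0$ as $\Lambda\to\infty$. Hence $|\nabla\mathsf R_t\varphi|^2$ is uniformly integrable. Also $a_P=\sup_{t,\varphi}\|t\nabla\mathsf R_t\varphi\|$ is finite, where $\|\cdot\|$ is the normalized $L^{2P+4}$ norm on $\mathcal W$.

If $|\nabla\varphi|$ is tame, we may instead use $\tilde XB\ge-t\sqrt S|\nabla\varphi|$ in \eqref{Eq: LP}. H\"older's inequality then gives $\|t\nabla\mathsf R_t\varphi\|\le C+C\|t\nabla\varphi\|^{1/3}$. Apply this in the identity
$$\mathsf R_t=\tfrac14\mathsf R_{t/2}+\tfrac34\mathsf R_t\mathsf R_{t/2}.$$
We obtain $a_P\le\frac12a_P+C+Ca_P^{1/3}$, so $a_P\le C$. Let $P\to\infty$.
\end{proof}

\begin{lemma}\label{Lem: weight}
There is $\theta_*=\theta_*(n)$ with $\mu_j\{\theta>\theta_*\}\to0$. Off sets of measure $o(1)$, $\theta$ agrees with a sequence $0\le\tilde\theta\le\min(\theta,\theta_*)$ which is bounded in $H^1$. On $\mathcal W$ we have
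$$\int\psi^2|\nabla\theta|^2\le C\int(\psi^2+|\nabla\psi|^2)\quad(\psi\in\mathcal L),\qquad \theta\le\mathsf R_t\tilde\theta+2t^2 .$$
\end{lemma}
\begin{proof}
In Lemma \ref{Lem: variation} keep $\hat g$ and $f$, and take $w'=w-\varepsilon\eta$ with $\eta\ge0$ bounded. Then $b=-2\varepsilon\eta$, and
$$\frac c\varepsilon\|\zeta-1\|_{H^1}^2+\int\zeta^2\big(4\nabla w\cdot\nabla\eta+c\eta-3\eta/\theta-C\varepsilon|\nabla\eta|^2\big)\le\varepsilon.$$
Choose $w_0$ with $6e^{-2w_0}\le c$. The choice $\eta=\Upsilon:=\min((w-w_0)_+,3)$ shows that $\{w\ge w_0+1\}$ is negligible. Put $\theta_*=e^{2w_0+6}$.

Next take $\eta=\theta\xi\vartheta(w)+C'\Upsilon$, where $\vartheta$ cuts off between $w_0+1$ and $w_0+2$. For large $C'$ the second summand absorbs the terms containing $\nabla w$ in the transition region. The main terms are
$$\int\zeta^2\vartheta\big(2\nabla\theta\cdot\nabla\xi+2\xi|\nabla\theta|^2/\theta-3\xi\big).$$
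For $\xi=\psi^2$, Cauchy's inequality gives the first estimate. The case $\psi=1$ shows that $\tilde\theta=\min(1,2\zeta)\vartheta\theta$ is bounded in $H^1$. Finally let $v=\mathsf R_t\tilde\theta$ and $\xi=(\theta-v-2t^2)_+$. Then $\nabla\theta\cdot\nabla\xi=|\nabla\xi|^2+\nabla v\cdot\nabla\xi$. By parts, the last term contributes $\int\xi(\theta-v)/t^2\ge2\int\xi$ in the limit. So $4\int\xi\le3\int\xi$, and $\xi=0$.
\end{proof}

\subsection{Volume comparison}\label{Sec: volume}
A Bishop inequality needs a density bound at small scales. We obtain it by minimizing twice. Let $\mathcal E^0$ be the functional with $\Theta(z)=z$. Fix a metric $\gamma_0$ and $\delta>0$, and suppose $\mathcal E^0(\gamma)>0$ for all $\gamma\ge\gamma_0$. Let $E_0$ be the infimum of these numbers. By Lemma \ref{Lem: weight} there is $\bar\gamma\ge\gamma_0$ with $\mathcal E^0(\bar\gamma)\le E_0+\delta$ and $\mu\{\theta>\theta_*\}\le\delta$.

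From now on $\Theta=z-\epsilon_0\Psi$, $\mathfrak m=2\theta_*^{N/2}\mathrm dv_{\bar\gamma}$, and $\gamma_j$ is a minimizing sequence for $\mathcal E$ among the metrics above $\bar\gamma$. Let $\mathcal K\subset\mathcal W$ be the limit of the sets $\{\mathrm d\mu_j/\mathrm d\mathfrak m>12\}$, and put $\Omega=\{\theta>0\}\setminus\mathcal K$. Every point of $\mathcal W$ has a limit in $W$, which we call its \emph{position}.

\begin{lemma}\label{Lem: points}
We have $\mu(\mathcal W)\le C(E_0+\delta)$ and $\mu(\mathcal K)\le C\delta$. Up to a null set, $\Omega$ is a countable union of sets on each of which every uniformly bounded family in $\mathcal L$ consists of uniformly Lipschitz functions of the position.
\end{lemma}
\begin{proof}
Call $\int\Psi(\phi^p\mathrm dv_\gamma/\mathrm d\mathfrak m)\,\mathrm d\mathfrak m$ the excess of $\phi$. If $\bar\phi$ attains $\mathcal E^0(\bar\gamma)$, the excess of $\bar\phi\psi$ is at most $C\int(\psi^{p/2}-1)^2\bar\phi^p\mathrm dv_{\bar\gamma}+2\delta$. As $\epsilon_0$ is small, \eqref{Eq: concave} gives $\mathcal E(\bar\gamma)\le E_0+3\delta$. So we may assume $\mathcal E(\gamma_j)\le E_0+4\delta$.

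Let $\phi_j$ attain $\mathcal E(\gamma_j)$, and let $\phi_j\psi_j$ attain $\mathcal E^0(\gamma_j)\ge E_0$. Then $\phi_j\psi_j$ has excess at most $C\delta$, and $\int(\psi_j^{p/2}-1)^2\le C\delta$ by \eqref{Eq: concave}. Considering separately $\psi_j^p\ge1/4$ and $\psi_j^p<1/4$, we get $\mu(\mathcal K)\le C\delta$.

For $\varphi\in\mathcal L$ put $\psi=\varphi\tilde\theta^N$. Since $\gamma_j\ge\bar\gamma$,
$$|\nabla\psi|_{\bar\gamma}\mathrm dv_{\bar\gamma}\le|\nabla\psi|_{\gamma_j}\mathrm dv_{\gamma_j}\le C'(1+|\nabla\tilde\theta|+\omega)\,\mathrm d\mu_j .$$
On $(W,\bar\gamma)$ the difference quotient of $\psi$ at two points is bounded by the maximal function of this measure at those points. By the weak type inequality, at almost every point outside $\mathcal K$ the maximal function of $\omega\mu_j$ tends to zero, and that of $(1+|\nabla\tilde\theta|)\mu_j$ has a finite limit. The latter does not depend on $\varphi$. Dividing by the case $\varphi=1$ finishes the proof.
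\end{proof}

After removing a null set from $\Omega$, every $\varphi\in\mathcal L$ thus has a well defined value at every $x\in\Omega$. Define
$$d_x=\operatorname*{ess\,sup}_{\varphi\in\mathcal L}\min(|\varphi-\varphi(x)|,100),\quad B_r(x)=\{d_x<r\}\subset\mathcal W,\quad V_x(r)=\mu(B_r(x)).$$
Then $d_x\in\mathcal L$, $V_x(r)>0$, and $d_x(y)$ is a separable pseudometric on $\Omega$. We only use balls with centers in $\Omega$.

\begin{lemma}[Growth lemma]\label{Lem: growth}
For $x\in\Omega$, the function $r^{-C}V_x(r)$ is nonincreasing on $(0,40)$. On $(0,1)$ we have, in the sense of distributions,
\begin{equation}\label{Eq: growth}
r\frac{\mathrm d}{\mathrm dr}\log\frac{V_x(r)}{r^m}\le C\Big(r^2+\fint_{B_{2r}(x)}\min(r|\nabla w|,1)\Big)^\alpha .
\end{equation}
\end{lemma}
\begin{proof}
Represent $d=d_x$ by $0\le\varphi\le100$ with tame error $\omega$. Fix $P=8N$. For large $\Lambda$ solve
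$$H=\Lambda(s-\tfrac12)+D+\varepsilon u,\qquad D=\Lambda^{5/2}(u-2\varphi)_+^4 .$$
The maximum principle gives $0\le u\le201$. We first take the limit in $j$ and then let $\Lambda\to\infty$.

{\it Step 1. Gradient estimate.} Put $z=\Lambda(s-\frac12)-C_1\sqrt\Lambda$ and take $\chi=z_+^P$ in \eqref{Eq: Bochner}. Where $z>0$ we have $H\ge z+C_1\sqrt\Lambda+D$ and
$$XH\ge Xz-C\sqrt\Lambda(D+\sqrt\Lambda)(1+\omega).$$
By parts, $z_+^PXz$ becomes $-z_+^{P+1}H/(P+1)$. For large $C_1$, both negative terms are absorbed by $\chi H^2/N$. Hence $\int\zeta^2(z_+^P+z_+^{P-1}|\nabla z|^2)\to0$, and $\{z\ge1\}$ is negligible. Off this set $|\nabla u|\le1+C\Lambda^{-1/2}$. If $\tau$ is a corresponding cutoff, then $\int(1-\tau)Xu=-\int u\Div((1-\tau)X)\to0$. So this set may be ignored when the equation is tested against functions of $u$ and $d$.

{\it Step 2. Convergence to $d$.} Since $\int H=0$, we have $\int D\le\Lambda\mu(\mathcal W)/2$. Thus $(u-2d)_+\to0$ in measure as $\Lambda\to\infty$. By Step 1, $u(x)\to0$ and $u\le d+o(1)$ on $\{d<100\}$. On this set $D$ is therefore supported where $u$ and $d$ are $o(1)$. Testing against functions of $d$ and using $s\le\frac12+o(1)$, we see that $s\to\frac12$ in measure on $\{0<d<100\}$.

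For $0<\lambda<1$, test against $E=e^{\Lambda(\lambda d-u)/2}$. Since $E\le1$ where $D>0$,
$$\int E\big(\sqrt s(|\nabla u|-\lambda)+1-2s\big)\le\mu(\mathcal W).$$
The bracket has a positive lower bound for $s\le\frac12+o(1)$. Hence $u\ge\lambda d-o(1)$ in measure, and $\min(u,100)\to d$ in measure.

{\it Step 3. Riccati inequality.} Put $K=\sqrt2\Lambda(s-\frac12)$ and $Z=uK-c_0$, where $c_0>0$. Let $r<40$, and let $\eta(u)$ be a high power of a cutoff which rises on $[r_1,2r_1]$ and falls on $[r,2r]$. Let $\psi=u^i\eta$ with $i=1$ or $2$. In \eqref{Eq: Bochner} take
$$\chi=\vartheta(s)\,u\psi Z_+^P+C'(s-\tfrac35)_+^P,$$
where $\vartheta$ cuts off between $2/3$ and $3/4$. For large $C'$ we have $\chi_s\ge0$. The contributions of $\vartheta'$ and of the second summand are bounded below, after Cauchy's inequality, by bounded functions on the negligible set $\{s\ge3/5\}$ and a tame error. They may be discarded.

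In the limit in $j$, where $\psi Z_+\ne0$ we have $K=\sqrt2H$, $Z=O(\sqrt\Lambda)$ and $\sqrt2Xu=1+O(\Lambda^{-1/2})$. There we also have $2\mathcal A\ge\mathcal A^*-CK|\nabla s|$, with
$$\mathcal A^*=\max\Big\{\frac{K^2}N,\frac{(K-3|\nabla w|)_+^2}{m-1}\Big\}.$$
The term $\nabla s\cdot\nabla\chi$ contains $c\Lambda u^2\psi Z_+^{P-1}|\nabla s|^2$. Before passing to the limit, we use it to absorb the terms linear in $\nabla s$. The remainder is $O(\Lambda^{-1/2})(1+\psi Z_+^{P+2})$. Now write $uXK=XZ-KXu$ and integrate $\psi Z_+^PXZ$ by parts. As $\Lambda\to\infty$ we obtain
\begin{multline}\label{Eq: Riccati}
\int\psi Z_+^P\Big(u\mathcal A^*-K-Cu-\frac{ZK}{P+1}\Big)\\ \le\int\frac{\psi'Z_+^{P+1}}{P+1}+o(1)\Big(1+\int\psi Z_+^{P+2}\Big).
\end{multline}

First take $i=2$ and $c_0$ a large constant. The bracket is then at least $(Z+c_0)^2/(2Nu)$. By Young's inequality, $\limsup\int u\eta Z_+^{P+2}\le Cr_1\mu(\mathcal W)$. Letting $r_1\to0$, we find that $(uK-C)_+\to0$ in $L^{P+2}$, locally on $\{0<u<40\}$.

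Next take $i=1$ and $c_0=m-1$. Then $u$ times the bracket is at least $Z/2-Cu^2-C(uK)^2\min(u|\nabla w|,1)$. Using the bound just proved and letting $r_1\to0$, we get
$$\limsup\int_{\{r'<u<r\}}Z_+^{P+1}\le C\int_{B_{2r}(x)}\big(r^2+\min(r|\nabla w|,1)\big)\qquad(r'>0).$$

Finally, $-\int k'(u)Xu=\int k(u)H$ for any test function $k$. Let $k(t)\ge0$ approximate $t\mathbf 1_{(0,r)}$. By Step 2,
$$rV_x'(r)\le(1+c_0)V_x(r)+\sup_{r'>0}\limsup\int_{\{r'<u<r\}}Z_+ .$$
The two choices of $c_0$, with H\"older's inequality, give the two assertions.
\end{proof}

By the first assertion Vitali's covering argument applies. In particular the maximal function $\mathsf MF(x)=\sup_{r\le1}\fint_{B_r(x)}F$ is locally of weak type $(1,1)$.

\begin{lemma}\label{Lem: Poincare}
Let $0\le\varphi\le1$ be a sequence bounded in $H^1$. For $x\in\Omega$ and $r\le1$,
\begin{equation}\label{Eq: Poincare}
\inf_{k\in\mathbf R}\fint_{B_r(x)}|\varphi-k|\le C\big(r+r\,\mathsf M|\nabla\varphi|(x)\big)^\alpha .
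\end{equation}
Moreover $\fint_{B_1(x)}\theta\ge c\,\theta(x)^C$ for almost every $x\in\Omega$.
\end{lemma}
\begin{proof}
Let $t\le1/2$, $v=\mathsf R_t\varphi$ and $\psi=(e^{-d_x/4t}-e^{-1/4t})_+$. Test the equation for $v$ against $\psi^2(\varphi-v)$ and $\psi^2v$. With Lemma \ref{Lem: resolvent} this gives
\begin{align*}
\int\psi^2(\varphi-v)^2&\le Ct\int\psi^2|\nabla\varphi|+Ce^{-1/2t}V_x(1),\\
\int\psi^2v^2&\le C\int_{B_1(x)}\varphi+Ce^{-1/2t}V_x(1).
\end{align*}
We also have $|v-v(x)|\le Cd_x/t$ on $B_1(x)$. By the first inequality and Lemma \ref{Lem: growth}, for $r\le t$ the left side of \eqref{Eq: Poincare} is at most
$$Cr/t+C(t/r)^C\big(t+t\,\mathsf M|\nabla\varphi|(x)\big)^{1/2}.$$
Optimizing in $t$ proves \eqref{Eq: Poincare}. For the last assertion take $\varphi=\tilde\theta/\theta_*$ and a rational $t$ comparable to a small multiple of $\theta(x)$. By Lemma \ref{Lem: weight}, $v\ge c\theta(x)$ on the ball of radius $c\theta(x)t$. Now use the second inequality.
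\end{proof}

\begin{proposition}[Bishop inequality]\label{Prop: Bishop}
For almost every $x\in\Omega$, the inequality $\mu(\mathcal K\cap B_2(x))\le c\,\theta(x)^CV_x(2)$ implies $V_x(1)\le C\theta(x)^{-C}$.
\end{proposition}
\begin{proof}
Write $\lesssim$ for inequalities up to a factor $C\theta(x)^{-C}$. By Lemma \ref{Lem: Poincare} there is $E\subset\Omega\cap B_1(x)$ on which $\theta\gtrsim1$, with $\mu(E)\gtrsim V_x(2)$. By Lemma \ref{Lem: weight}, $\fint_{B_2(x)}|\nabla\theta|\le C$. Vitali's argument gives a point $y\in E$ at which $E$ has lower density $\gtrsim1$ and
$$\mathsf M|\nabla\theta|(y)\lesssim1,\qquad \mathsf M\mathbf 1_{\mathcal K}(y)\lesssim\mu(\mathcal K\cap B_2(x))/V_x(2).$$
Summing \eqref{Eq: Poincare} over dyadic radii, we find $\theta_0\gtrsim1$ with $\fint_{B_r(y)}|\theta-\theta_0|\lesssim r^\alpha$. As $|\nabla\theta|=2\theta|\nabla w|$, the right side of \eqref{Eq: growth} at $y$ is $\lesssim r^{\alpha}$, for a smaller $\alpha$. Integrate up to a radius $\gtrsim1$ and use doubling. This gives
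$$V_x(1)\lesssim\liminf_{r\to0}r^{-m}V_y(r).$$

If $F$ is a Lipschitz function on $(W,\bar\gamma)$, then $|\nabla(\tilde\theta F)|\le|F||\nabla\tilde\theta|+C\operatorname{Lip}F$. So by \eqref{Eq: Poincare} the positions of the points of $B_r(y)$ concentrate at some $\bar y\in W$ as $r\to0$. Take $F=(1-\dist_{\bar\gamma}(\cdot,\bar y)/\rho)_+$ with $\rho$ small. The averages of $\theta F$ over $B_r(y)$ tend to $\theta_0$, and by \eqref{Eq: Poincare} they are within $C(r/\rho)^\alpha$ of it. Hence for some $r\gtrsim\rho$,
$$\tfrac12\theta_0V_y(r)\le\int_{B_r(y)}\theta F\le C\rho^m+C\,\mathsf M\mathbf 1_{\mathcal K}(y)V_y(r).$$
Here we used $\mu\le12\mathfrak m$ off $\mathcal K$. The hypothesis lets us absorb the last term, so $V_y(r)\lesssim r^m$.
\end{proof}

\subsection{A cover of bounded cost}
\begin{definition}
A closed Riemannian manifold $(\Sigma,G)$ with a map $\pi:\Sigma\to M$ and a function $\sigma$ is \emph{$\epsilon$-admissible} if some vector field $Z$ satisfies
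$$\mathcal R_\epsilon(G,Z):=R_G+2\Div_GZ-(1-\epsilon)|Z|^2>\tr_G\pi^*g_M+\sigma .$$
Its \emph{cost} is the measure $F_{k,l}(\sigma)\,\mathrm dv_G$, where $l\ge k\ge1$, and $F_{k,l}(\sigma)$ equals $(1+\sigma)^{-k}$ for $\sigma\ge0$ and $(1-\sigma)^l$ for $\sigma\le0$.
\end{definition}

By completing a square, admissibility implies that the operator $-\frac4{1-\epsilon}\Delta+R_G-\tr_G\pi^*g_M-\sigma$ is positive. Conversely, its first eigenfunction provides a gradient field $Z$. The function $F_{k,l}$ is convex, and
\begin{equation}\label{Eq: shift}
F_{k,l}(\sigma-t)\le(1+t)^{k+l}F_{k,l}(\sigma)\qquad(t\ge0).
\end{equation}

Fix a fine triangulation $T$ of $M$ whose simplices are uniformly bi-Lipschitz to a small regular simplex (see \cite{BDG}). We take $T$ to be a barycentric subdivision, so that its vertices fall into $n+1$ classes with disjoint open stars in each class.

\begin{proposition}\label{Prop: cover}
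There are $k$ and $L$, depending only on $n$, with the following property. For every $l\ge k$ and $\delta_0>0$ there are a $0$-admissible pair $(G,\sigma)$ on $W$, points $t_0,t_1\in\mathbf S^1$, and the following smooth functions $W\to[0,1]$ with gradient at most $C$.
\begin{itemize}
\item[(i)] Functions $\varphi_v$, for $v=1,\dots,J,\infty$, supported in closed sets $U_v$. The sets $\{\varphi_v=1\}$ cover $W$. For $v\ne\infty$, $U_v$ meets at most $L$ of the others and $\cost(U_v)\le C(n,l)$. Also $\cost(U_\infty)\le\delta_0$.
\item[(ii)] Functions $\varphi^{\rm out}$ and $\varphi^i$, where $i$ is a vertex of $T$ or the symbol $\rm in$. The sets $\{\varphi^i=1\}$ cover $W$. The supports of $\varphi^{\rm in}$ and $\varphi^{\rm out}$ are disjoint. For a vertex $i$, $\pi$ maps the support of $\varphi^i$ into the open star of $i$.
\end{itemize}
Near $M\times\{t_1\}$ we have $\varphi^{\rm out}=1$. Near $M\times\{t_0\}$ we have $\varphi_\infty=\varphi^{\rm in}=1$, and the other functions in {\rm (ii)} vanish.
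\end{proposition}
\begin{proof}
{\it Step 1. The initial metric.} Let $\gamma_0=\mathrm dt^2+\varrho(t)^2g$, and let $\eta_0=\eta_0(n)$ be small. On a long interval around $t_1$ let $\varrho$ be a large constant. There we choose $n+2$ functions with values in $[0,1]$ and $\gamma_0$-gradient at most $\eta_0$. One is a bump in $t$, equal to $1$ at $t_1$. Each of the others is supported over the open stars of one class of vertices. At every point of the support of the bump, one of these equals $1$.

On another interval let $\varrho$ be a constant so small that
$$R_{\gamma_0}-\tr_{\gamma_0}q=R(g)/(2\varrho^2)\ge1.$$
This is where positive scalar curvature enters. Since
$$\mathcal E^0(\gamma_0)\le C\int(1+\tr_{\gamma_0}q-R_{\gamma_0})_+^{N/2}\mathrm dv_{\gamma_0},$$
we can make this second interval arbitrarily long while keeping a fixed bound on $E_0$.

Apply Section \ref{Sec: volume} with a small $\delta$. Among many disjoint $\eta_0$-Lipschitz bumps on the second interval, one has support of arbitrarily small $\mu$-measure. Let $t_0$ be its center, and add this bump to our list of $\eta_0$-Lipschitz functions.

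If instead $\mathcal E^0(\gamma)=0$ for some $\gamma\ge\gamma_0$, a small multiple of the first eigenfunction gives a triple with $\mathcal S\ge0$ and arbitrarily small mass. In that case the argument below applies with $J=0$.

{\it Step 2. The cover in the limit.} Let $\Omega'$ consist of the $x\in\Omega$ with $\theta(x)\ge\delta^c$ and $\mu(\mathcal K\cap B_2(x))\le\sqrt\delta\,V_x(2)$. For small $c$, Proposition \ref{Prop: Bishop} applies on $\Omega'$. By Lemma \ref{Lem: points} and Vitali's argument, $\int_{\mathcal W\setminus\Omega'}\theta\to0$ as $\delta\to0$.

Take a large finite part $x_1,\dots,x_J$ of a maximal $1$-separated subset of $\Omega'$. For a sufficiently large $k_0(n)$, Proposition \ref{Prop: Bishop} and doubling give $\int_{B_3(x_v)}\theta^{k_0}\le C$. The integral of $\theta^{k_0}$ outside $\bigcup B_2(x_v)$ is as small as we like.

Call two centers adjacent if their distance is at most $10$. Each is adjacent to boundedly many others, so they fall into boundedly many classes without adjacent pairs. For each class take two functions in $\mathcal L$. The first equals $1$ on the balls $B_2(x_v)$ of the class and $0$ outside the balls $B_3(x_v)$. The second takes distinct constant values on these balls $B_3(x_v)$. Let $\omega$ be a common tame error.

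{\it Step 3. Making the functions Lipschitz.} We return to $W$, with $j$ large. Let $\bar w\le w$ be a smooth $1$-Lipschitz truncation of $w$ at the level $\frac12\log\theta_*$. Add to $f$ a small constant multiple of the function $\tau^2$ in \eqref{Eq: tame}. This changes $\mu$ by a bounded factor, and gives
\begin{equation}\label{Eq: reserve}
R_f-2|\nabla\bar w|^2-\tr q\ge e^{-2\bar w}+c\omega^2-C .
\end{equation}
We now replace the metric by its sum with $\mathrm du^2$, a bounded number of times. By Lemma \ref{Lem: stretch}, each replacement preserves $\mu$ and multiplies the volume element by $\mathsf w=\sqrt{1+|\nabla u|^2}$. It adds at least $H^2+2XH+2(X\bar w)^2$ to the left side of \eqref{Eq: reserve}. We use two equations.

(a) Given $\varphi\in\mathcal L$ and $0<\eta\le1$, solve $H=h_j(y)$ with $y=(u-\eta\varphi)/\eta^2$. Here $h_j$ is $C_2\tan(\pi y/2)$, continued smoothly with bounded slope once its slope reaches $\Lambda_j$, and $\Lambda_j\to\infty$ slowly. We have
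$$Xy\ge\tfrac12(\mathsf w-1)-C(1+\omega/\eta).$$
For large $C_2$ the term $H^2$ absorbs $Ch_j'$ up to a constant. The term $C\Lambda_j\omega/\eta$ is at most a small multiple of $\omega^2$ plus $1+\ell_j$, where $\ell_j\to0$ in every $L^r$ if $\Lambda_j$ grows slowly enough. So, apart from this multiple of $\omega^2$, the gain is at least $c\mathsf w-C-\ell_j$.

Testing the equation against $\min(y_\pm,1)$ shows that $\int|h_j(y)|$ is bounded. Hence $|y|<1$ on $\mathcal W$. Thus $u/\eta$ is $\eta^{-1}$-Lipschitz in the new metric, and is within $\eta$ of $\varphi$ off a set of measure $o(1)$.

(b) Given a smooth $\varphi$, solve $H=\lambda h(u-\varphi)$, where $\lambda=1$ or $\lambda=e^{-\bar w}$. Here $h$ blows up at $\pm1/10$ and satisfies $c\le h'\le C(1+|h|^{3/2})$. With $\mathsf g=|\nabla\varphi|/\lambda$, the gain is at least
$$\tfrac12H^2+2\lambda h'(\mathsf w-1-|\nabla\varphi|)\ge c(\mathsf w-1)-C\lambda^2(\mathsf g+\mathsf g^4).$$
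The function $u$ is $1$-Lipschitz in the new metric, and $|u-\varphi|<1/10$ everywhere.

Apply (a) to the first function of each class with $\eta=1/10$. Apply it to the second with $\eta$ much smaller than the gaps between its values. Products of cutoffs of the two results give functions $\varphi_v'$ with gradient at most $C'$. Off a set of measure $o(1)$, they have gradient at most $C$, equal $1$ on $B_2(x_v)$, and vanish outside $B_3(x_v)$.

Subtract from $\varphi_v'$ all non-adjacent $\varphi'_{v'}$, and compose with a cutoff that vanishes below $1/2$. The new functions $\varphi_v''$ have the same properties, and their supports $U_v$ are disjoint for non-adjacent centers.

Apply (b) with $\lambda=1$ to the sum of the $\varphi_v''$ in each class. The loss is again of the form $C+\ell_j$. Apply (b) with $\lambda=e^{-\bar w}$ to the $n+3$ functions of Step 1. For these $\mathsf g\le\eta_0$, so the total loss is at most $\frac12e^{-2\bar w}$.

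Cutoffs of the resulting functions give (ii) and the $\varphi_v$. Namely, $\varphi_v=1$ at the points of $U_v$ where the function of its class is at least $1/2$. We let $\varphi_\infty=1$ near $t_0$ and wherever all class functions are at most $1/2$. Its support $U_\infty$ lies in the union of the support of the bump at $t_0$ and the set where all class functions are at most $3/4$.

{\it Step 4. The cost.} The final metric $G$ is $0$-admissible with
$$\sigma\ge c\Big(e^{-2\bar w}+\sum\mathsf w\Big)-C-\ell_j,\qquad \mathrm dv_G\le Ce^{-2\bar w}\prod\mathsf w\;\mathrm d\mu.$$
The number of factors is bounded in terms of $n$. So for large $k(n)$, \eqref{Eq: shift} bounds the cost by $C(n,l)(1+\ell_j)^{k+l}e^{2k_0\bar w}\mu$. For a suitable large $j$, Step 2 gives the required estimates.
\end{proof}

\subsection{Cut-and-paste}\label{Sec: cut}
In the next lemma the constants also depend on $\epsilon$, $k$, $l$ and the gradient bound.

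\begin{lemma}[Cutting lemma]\label{Lem: cutting}
Let $(\Sigma,G,\sigma)$ be oriented and $\epsilon$-admissible with $Z=\nabla f$, where $0<\epsilon\le1/18$ and $1\le\dim\Sigma\le7$. Let $|\nabla\varphi|\le C$, and let $\vartheta\ge0$ be continuous. Then there is a closed hypersurface $S\subset\{1/4<\varphi<3/4\}$ bounding a region that contains $\{\varphi\ge3/4\}$ and misses $\{\varphi\le1/4\}$. It carries functions $f_S,\sigma_S$ with
\begin{equation}\label{Eq: cut}
\mathcal R_{3\epsilon}(G|_S,\nabla f_S)-(1-3\epsilon)H_f^2>\tr_S\pi^*g_M+\sigma_S .
\end{equation}
For every component $U$ of $\{1/4<\varphi<3/4\}$, and for $\psi=1$ and $\psi=\vartheta$,
$$\int_{S\cap U}\psi F_{k+1,l-1}(\sigma_S)\le C\int_U\psi F_{k,l}(\sigma).$$
\end{lemma}
\begin{proof}
We treat each $U$ separately, after shrinking it to a band between regular values. Take a multiple $h$ of the tangent of an affine function of $\varphi$, blowing up at the two ends of the band, with $\epsilon h^2/2-2|\nabla h|\ge-C$. For $t\in[0,1]$ let $S_t=\partial E_t$ be a minimizing $\mu$-bubble with weight $e^{-f}$ and prescribed curvature $H_f=h+t$. It exists and is smooth; see \cite[Proposition 2.1]{Zhu21} and \cite[Section 3]{CL}.

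The usual comparison with unions and intersections shows that $E_t$ increases with $t$. So for almost every $t$ the minimizer is unique and its volume is differentiable in $t$. At such $t$, the $S_{t'}$ converge smoothly to $S_t$ as $t'\downarrow t$. Their heights over $S_t$, divided by $t'-t$, are nonnegative, bounded in $L^1$, and solve linear elliptic equations with right side tending to $1$. A subsequence therefore converges to a velocity $v>0$, for which $\partial_\nu H_f=\partial_\nu h+1/v$. By monotonicity we can choose $t$ with
$$\int_{S_t}v\psi F_{k,l}(\sigma)\le3\int_U\psi F_{k,l}(\sigma)$$
for both choices of $\psi$.

Put $S=S_t$ and $f_S=f-\log v$. In \eqref{Eq: leaf} use
$$|\nabla f|^2\le2|\nabla f_S|^2+2|\nabla\log v|^2+2H_f^2+12|A|^2.$$
The left side of \eqref{Eq: cut} is then at least $\mathcal R_\epsilon(G,\nabla f)+2/v+\epsilon H_f^2-2|\nabla h|$. So we may take $\sigma_S=\sigma+2/v-C$. The cost estimate follows from \eqref{Eq: shift} and the elementary inequality $F_{k+1,l-1}(\sigma+2/v)\le vF_{k,l}(\sigma)$.
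\end{proof}

Consider the products $\varphi_v\varphi^{\rm out}$ and $\varphi_v\varphi^i$ from Proposition \ref{Prop: cover}. Divide them into a bounded number of \emph{colors}, so that functions of the same color have disjoint supports. The functions with $v=\infty$ get colors of their own. Let $\Phi_b$ be the sum of the functions of color $b$. For a set $I$ of colors put
$$A_I=\{0<\Phi_b<1\text{ for all }b\in I\}.$$
All chains are taken mod $2$. For $X\subset M$, let $B(X)$ be the space of boundaries of singular $2$-chains in $X$.

\begin{proposition}\label{Prop: clean}
For a suitable $l=l(n)$, we can change $\pi$ arbitrarily little in $C^0$, and change the $\Phi_b$ without shrinking $\{\Phi_b=0\}$ or $\{\Phi_b=1\}$, so that the following holds. For $m-2\le|I|\le m$ the map $\pi|_{A_I}$ factors as
$$A_I\xrightarrow{\ \rho_I\ }S_I\xrightarrow{\ \iota\ }M,$$
where $S_I$ is a closed oriented manifold of dimension $m-|I|$. Call a component of $S_I$ \emph{near $v$} if it meets $\rho_I(A_I\cap U_v)$. Let $\Gamma\subset M$ be the union of the images of all the circles.
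\begin{itemize}
\item[(1)] The image of every connected surface has area at most $C$. For $v\ne\infty$, consider the components near $v$. The number of points, the total length of the images of the circles, the total area of the images of the non-spherical surfaces, and the total genus of the surfaces of genus at least two are at most $C$.
\item[(2)] If $I$ contains a color with $v=\infty$, then $S_I$ is empty for $|I|=m$, and its image has length at most $C\delta_0$ for $|I|=m-1$.
\end{itemize}
Moreover the circles are divided into \emph{ordinary} and \emph{special} ones, as follows.
\begin{itemize}
\item[(3)] The part of $A_I$ over an ordinary circle meets no $A_{\{b\}}$ with $b\notin I$.
\item[(4)] Fix $v\ne\infty$. Consider the loops and paths in $A_I\cap U_v$ over special circles, where the endpoints of paths lie in $\bigcup_{b\notin I}A_{\{b\}}$. Their $\pi$-images span a space of dimension at most $C$ modulo $B(\Gamma)$.
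\item[(5)] Let $S$ be a torus in $S_I$. Consider the loops in the sets $A_{I\cup\{b\}}$ which lie over $S$ and over an ordinary circle. Their $\pi$-images span a space of dimension at most one modulo $B(\iota(S)\cup\Gamma)$.
\end{itemize}
\end{proposition}
\begin{proof}
We treat the sets $I$ one at a time, in order of decreasing size, and within $I$ one color at a time. The number of operations is bounded in terms of $n$. Each replaces $(\epsilon,k,l)$ by $(3\epsilon,k+1,l-1)$, so we start with $\epsilon$ small and $l$ large. To \emph{sharpen} $\Phi_b$ means to compose it with a steeper cutoff that fixes $1/2$.

{\it Step 1. Pasting a neck.} Suppose $d$ colors of $I$ have been treated. The inductive hypothesis is that $W$ contains a Riemannian product $\Sigma\times\square$, where $\Sigma$ is closed and admissible, and $\square\subset\mathbf R^d$ is a cube of definite size with coordinate $y$. On this box:
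\begin{itemize}
\item $\pi$ and $\sigma$ do not depend on $y$;
\item the $d$ treated functions are increasing functions of the respective coordinates, equal to $1/2$ at the origin;
\item the other $\Phi_b$ vary arbitrarily little with $y$.
\end{itemize}
Also, the set where all $d$ treated functions lie in $(0,1)$ has closure in the interior of the box. For $d=0$ take $\Sigma=W$.

Apply Lemma \ref{Lem: cutting} to $\Sigma$ and the next function $\Phi$. Write the metric near $S$ as $\mathrm dt^2+G_t$. For tiny $r$, let $0\le b(t)\le1/r$ equal $1/r$ on $[-r,r]$ and vanish outside $[-2r,2r]$. Let $\ell(y)$ be a high power of a bump which is supported well inside $\square$ and equals $1$ on $\frac12\square$. Put
$$\lambda=1+\ell(y)b(t),\qquad G'=\lambda^2\mathrm dt^2+G_t+\mathrm dy^2 .$$
With $A$ and $H_f$ computed for the level sets of $t$ in the old metric, set
$$Z'=Z^T+\Big(\frac{\tr A}\lambda-H_f\Big)\frac{\partial_t}\lambda,\qquad Z^T=\frac1\lambda\nabla^Tf+\Big(1-\frac1\lambda\Big)\nabla^Tf_S .$$
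This equals $\nabla f$ where $\lambda=1$. A direct computation gives
\begin{multline*}
\mathcal R_{3\epsilon}(G',Z')=\mathcal R_{3\epsilon}(G_t,Z^T)-(1-3\epsilon)H_f^2-\frac{2\partial_tH_f+6\epsilon H_f\tr A}{\lambda}\\
-\frac{|A|^2-3\epsilon(\tr A)^2}{\lambda^2}-\frac{2b\,\Delta\ell}{\lambda}.
\end{multline*}
The numerator over $\lambda^2$ is nonnegative, $\lambda^{-2}\le\lambda^{-1}$, and $\mathcal R$ is concave in the vector field. Hence $\mathcal R_{3\epsilon}(G',Z')$ is at least
$$\frac1\lambda\mathcal R_{3\epsilon}(G,\nabla f)+\Big(1-\frac1\lambda\Big)\Big(\mathcal R_{3\epsilon}(G_t,\nabla^Tf_S)-(1-3\epsilon)H_f^2-\frac{2\Delta\ell}\ell\Big).$$

Precompose $\pi$ with a map which collapses $\{|t|\le2r\}$ to $t=0$ over the support of $\ell$, and is the identity for $|t|\ge\sqrt r$ and near $\partial\square$. As $r\to0$ this map can be taken $(1+o(1))$-Lipschitz, with displacement $o(1)$. By \eqref{Eq: cut}, the admissibility inequality holds on the box with
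$$\sigma'=\frac\sigma\lambda+\Big(1-\frac1\lambda\Big)\Big(\sigma_S-\frac{2\Delta\ell}\ell\Big)-1 .$$
Take a quadratic partition of unity in $y$ whose gradient is supported where $\ell=0$. It combines this inequality with the old operator inequality on $W$, at the price of subtracting a constant from $\sigma$ everywhere. By \eqref{Eq: shift} this multiplies costs by a constant.

Since $\ell$ is a high power, $\ell(1+2|\Delta\ell|/\ell)^{k+l}\le C$. Convexity and \eqref{Eq: shift} give, for $F=F_{k+1,l-1}$,
$$\lambda F(\sigma')\le CF(\sigma)+Cb\,F(\sigma_S).$$
Each set $U\times\square$ lies in one $U_v$, and the new cost in it is at most $C$ times the old one. So the bounds $\cost(U_v)\le C$ persist. To preserve $\cost(U_\infty)\le C\delta_0$, take a continuous majorant of $\mathbf 1_{U_\infty}$ whose cost integral is at most $C\delta_0$, and use its integral over $\square$ as $\vartheta$ in Lemma \ref{Lem: cutting}.

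On $\{|t|\le r\}\times\frac12\square$, in the coordinate $(1+1/r)t$, the data converge smoothly to product data over $S$ as $r\to0$. A small perturbation makes them exactly a product on a smaller box. Using a cutoff in $y$ supported in $\frac12\square$, replace $\Phi$ by a function which passes from $0$ to $1$ inside this neck and is constant on either side. Sharpen the previous $d$ functions. The gradients remain bounded, and the inductive hypothesis holds for $d+1$.

When $I$ is exhausted, let $S_I$ be the last cross-section. The factorization of $\pi$ holds on a neighborhood of $\overline{A_I}$. It survives all later operations, since these shrink $A_I$ and precompose $\pi$ with maps of arbitrarily small displacement.

{\it Step 2. Gauss-Bonnet estimates.} The box over a component $S$ of $S_I$ lies in one $U_{v'}$. So $S$ has bounded cost, and so does the union of the components near any $v\ne\infty$. In the situation of (2), the total cost is at most $C\delta_0$. Testing admissibility against the constant function gives
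$$\int_S(\tr_S\iota^*g_M+\sigma)\le\int_SR_S .$$
For a surface this yields $2\area(\iota)\le4\pi\chi(S)+\cost(S)$. For a circle it yields $\int_S(1+\tr_S\iota^*g_M)\le C\cost(S)$, which bounds the lengths of both $S$ and $\iota(S)$. For a point it yields $\cost(S)\ge1$. This proves (1) and, for small $\delta_0$, (2).

{\it Step 3. The circles.} When a circle $S\subset S_I$ is created, the sets of size $m$ have already been treated. So $\iota$ is constant on each component of $S\cap A_{\{b\}}$ for $b\notin I$. Call $S$ special if one of these components contains a point with $\Phi_b\in[1/4,3/4]$. Such a component is all of $S$ or an arc of length at least $c$. Hence there are boundedly many such arcs near $v$.

Now sharpen all functions, so that they are constant below their old value $1/3$ and above their old value $2/3$. Then (3) holds, and the endpoints in (4) project into the components just described. The first homology of a circle relative to $i\ge1$ arcs has dimension at most $i$. This proves (4).

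After all circles have been created, let $O_S=\rho_I^{-1}(S)$. By (3) these open sets are pairwise disjoint for ordinary circles. Sharpen once more before treating the surfaces. Since later collars are arbitrarily thin, a loop over an ordinary circle $S'$ projects to a loop in $S\cap O_{S'}$ on the torus $S$.

If the projected loops span at most a line in $H_1(S;\mathbf Z_2)$, then (5) is clear. Otherwise two of them generate $H_1(S;\mathbf Z_2)$. These two intersect, so they belong to the same circle $S'$. Their $\pi$-images are multiples of $\iota_*[S']$ modulo $B(\Gamma)$, and (5) follows again.
\end{proof}

\section{Proof of main theorems}
\subsection{From chains to slicings}
A \emph{carrier} is a finite union of Lipschitz images of triangles in $M$. Its area is its Hausdorff measure. Consider the full simplicial complex whose vertices are carriers of area at most $A$, with repetitions allowed. Let $\mathcal C(A)$ be the complex of finite sums
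$$\sum\rho\otimes z_\rho,\qquad z_\rho\in\bigcap_{X\in\rho}B(X),$$
with differential $\rho\otimes z\mapsto\partial\rho\otimes z$.

Let $T'$ be the barycentric subdivision of $T$. For a simplex $\rho$ of $T$, let $\St\rho$ be its closed star in $T$, and let $\rho^\vee$ be its dual cell. Identify a vertex $i$ of $T$ with the carrier formed by the $2$-skeleton of $T'$ in $\St i$. Then
$$\mathfrak o=\sum_{\dim\rho=n-2}\rho\otimes\partial\rho^\vee$$
is a cycle in $\mathcal C(1)$.

\begin{lemma}\label{Lem: realize}
If $\mathfrak o$ is a boundary in $\mathcal C(A)$, where $A\ge1$, then $M$ has a slicing whose slices have area at most $CA$.
\end{lemma}
\begin{proof}
Take a very fine subdivision of $T'$ with uniformly shaped simplices. Replace each carrier involved by the $2$-skeleton of the smallest subcomplex containing it, and approximate all the chains simplicially at the same time. The Minkowski content of a carrier equals its area \cite[3.2.39]{Fed}, so the new carriers have area at most $CA$.

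Subdivide barycentrically a finite complex of carriers that contains $T$ and the bounding chain. Assign to a flag $\rho_0\subset\dots\subset\rho_j$ the union of the carriers in $\rho_0$. Let $Q$ be the $(n-2)$-skeleton of this subdivision. Let $Y_1\subset Q\times M$ be the union of the products of its simplices with their assigned sets. The slices of $Y_1$ have area at most $CA$.

Each coefficient of the subdivided bounding chain is the boundary of a $2$-chain in the assigned set. Replace the coefficients by these $2$-chains and take the boundary in the first factor. The result is an $n$-chain in $Y_1$ with boundary $\sum\rho\times\partial\rho^\vee$.

Every $n$-simplex of $T'$ is the join of a face $\alpha$ in the $(n-2)$-skeleton of $T$ and an edge $e$ in the dual $1$-skeleton. Let $Y_0$ be the union of the cells $\alpha\times\operatorname{Cone}(e)$. Map $\{x\}\times\operatorname{Cone}(e)$ linearly onto the join of $x$ and $e$. The sum of these cells also has boundary $\sum\rho\times\partial\rho^\vee$, and each slice of $Y_0$ consists of boundedly many small triangles.

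Glue $Y_0$ to $Y_1$ along the cells $\alpha\times e$. The two chains add up to a cycle. It has degree one over $M$, because $Y_0$ covers a generic point once and the image of $Y_1$ is two-dimensional.
\end{proof}

\begin{lemma}\label{Lem: zigzag}
For the simplices $\rho$ of $T$, let $z_\rho$ be simplicial $(n-\dim\rho)$-chains of $T'$ in $\St\rho$. Suppose $\partial z_\rho$ is the sum of the $z_{\rho'}$ over the simplices $\rho'$ having $\rho$ as a facet, and $\sum_iz_i=[M]$. Then $\sum_{\dim\rho=n-2}\rho\otimes\partial z_\rho$ is homologous to $\mathfrak o$ in $\mathcal C(1)$.
\end{lemma}
\begin{proof}
Consider the double complex $\bigoplus_\rho\rho\otimes C_*(\St\rho)$. For each simplex of $T'$, the $\rho$ whose closed stars contain it form a closed star in $T$, which is contractible. So the double complex computes $H_*(M)$. The total cycles $\sum\rho\otimes z_\rho$ and $\sum\rho\otimes\rho^\vee$ both represent $[M]$, and hence differ by the total boundary of some $\sum\rho\otimes y_\rho$. The required homology is $\sum_{\dim\rho=n-1}\rho\otimes\partial y_\rho$.
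\end{proof}

\subsection{Selection argument}
Apply Propositions \ref{Prop: cover} and \ref{Prop: clean}, with $C\delta_0$ smaller than $1$ and much smaller than the convexity radius of $(M,g_M)$. Order the modified functions as follows: first those coming from $\varphi_v\varphi^{\rm out}$, then those from $\varphi_\infty\varphi^i$, then the rest. Choose for each a level near $1/2$ so that all the level sets are transverse.

The \emph{cell} of a function is the part of $M\times[t_0,t_1]$ where it is at least its level and all earlier functions are at most theirs. Cells of the first group are \emph{outer}. The others are \emph{inner}, and are written $\mathsf c=(v,i)$. An inner cell is \emph{finite} if $v\ne\infty$. Only one cell meets $M\times\{t_0\}$, and only outer cells meet $M\times\{t_1\}$.

For a set $\tau$ of at least two cells, not all outer, let $\tau^*$ be their intersection. It is a manifold with corners of dimension $m+1-|\tau|$, and
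$$\partial\tau^*=\sum_{\mathsf c\notin\tau}(\tau\cup\{\mathsf c\})^*.$$
It lies in $A_{I(\tau)}$, where $I(\tau)$ consists of the colors of all members of $\tau$ except the last. For a set $\rho$ of inner cells put
$$N_\rho=\sum_{\mathsf c\text{ outer}}(\rho\cup\{\mathsf c\})^*.$$
These chains stratify the boundary between the inner and outer regions, which has degree one over $M$. Cells with $i={\rm in}$ do not meet this boundary.

Triangulate the boundary compatibly, and let $\pi'$ be a simplicial approximation of $\pi$ on it, with values in $T$. For an inner cell $\mathsf c=(v,i)$ with $i\ne{\rm in}$, form the union of
\begin{itemize}
\item the $\pi$-images of the one-dimensional $N_\rho$ with $\mathsf c\in\rho$;
\item the segments from $\pi(x)$ to $\pi'(x)$, for $x$ in the zero-dimensional $N_\rho$ with $\mathsf c\in\rho$;
\item the $1$-skeleton of $\St i$.
\end{itemize}
Let $K_{\mathsf c}$ be the cone from $i$ over this set, together with the carrier of the vertex $i$. For $i={\rm in}$ put $K_{\mathsf c}=\emptyset$. If $\mathsf c$ is finite, then $\area K_{\mathsf c}\le C$ by Proposition \ref{Prop: clean}(1).

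Suppose $\mathsf c$ is not finite, $\mathsf c\in\tau$, $|\tau|\ge m$, and $\tau$ has at most one outer cell. By our ordering, $I(\tau)$ contains a color with $v=\infty$. So by Proposition \ref{Prop: clean}(2) all such $\pi(\tau^*)$ lie in a union of closed curves of total length at most $C\delta_0$. Let $X_{\mathsf c,0}$ consist of $K_{\mathsf c}$ and a cone over each component of this union. Its area is at most $C$, and every $1$-cycle in the union bounds in it.

\begin{proposition}\label{Prop: selection}
There are carriers $X_{\mathsf c,0}\supset K_{\mathsf c}$ of area at most $C$ for the finite cells too, such that, with each inner cell $\mathsf c$ identified with $X_{\mathsf c,0}$, the cycle
$$\mathfrak o_N=\sum_{|\rho|=n-1}\rho\otimes\pi_\#\partial N_\rho$$
is a boundary in $\mathcal C(C)$.
\end{proposition}
\begin{proof}
An \emph{edge} $e$ is a component of some $\tau^*$, where $|\tau|=m$ and $\tau$ has at most one outer cell. It is an \emph{interior} edge if $\tau$ has no outer cell, and a \emph{boundary} edge otherwise. It is \emph{free} if it is interior and lies over an ordinary circle. Free edges are loops, by Proposition \ref{Prop: clean}(3). We write $e$ also for the chain $\pi_\#e$.

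For each subset $\sigma\subset\tau$ of $n$ inner cells, $e$ lies in $\partial\sigma^*$, and therefore over a connected surface $S\subset S_{I(\sigma)}$. We then say that $e$ \emph{belongs to} $(\sigma,S)$. Put $B_S=B(\iota(S)\cup\Gamma)$. The edges belonging to $(\sigma,S)$ form the boundary of the part of $\sigma^*$ over $S$, so their sum lies in $B_S$.

\emph{Discard} a free edge if it lies in $B_S$ for one of the pairs $(\sigma,S)$ to which it belongs. Call a $1$-cycle \emph{light} if it bounds in the union of $\Gamma$ and the images of at most two connected surfaces. Discarded edges are light, and a light cycle bounds in a carrier of area at most $C$.

{\it Step 1. The carriers.} Let $\mathsf c=(v,i)$ be finite. Let $X_{\mathsf c}$ be the union of $\Gamma$, $K_{\mathsf c}$ and the images of the non-spherical surfaces near $v$. Its area is at most $C$. Let $E_{\mathsf c}$ be the space of $1$-chains spanned by $B(X_{\mathsf c})$, by the chains in Proposition \ref{Prop: clean}(4), and by the images of the cycles on the surfaces of genus at least two near $v$. Then $\dim E_{\mathsf c}/B(X_{\mathsf c})\le C$.

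Every edge in $\mathsf c$ which is not free lies in $E_{\mathsf c}$. Indeed, it either lies over a special circle or is a loop that bounds in $K_{\mathsf c}$.

For a class $\lambda$ of $1$-chains modulo $E_{\mathsf c}$, consider the light cycles in $E_{\mathsf c}+\langle\lambda\rangle$. They span a space of bounded dimension modulo $B(X_{\mathsf c})$. Adding to $X_{\mathsf c}$ carriers for a basis, we obtain a carrier $X_{\mathsf c,\lambda}$ of area at most $C$ in which all of them bound.

The \emph{label} of an edge at a finite cell $\mathsf c\in\tau$ is its class modulo $E_{\mathsf c}$. Its label at any other inner cell of $\tau$ is $0$. Let $[e]$ be the simplex whose vertices are the $X_{\mathsf c,\lambda}$, where $\mathsf c$ runs over the inner cells of $\tau$ and $\lambda$ is the label at $\mathsf c$. Define
$$\mathfrak b=\sum_{e\text{ interior, not discarded}}\partial[e]\otimes e+\sum_{e\text{ boundary}}[e]\otimes e .$$
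All labels of boundary edges vanish, so $\partial\mathfrak b=\mathfrak o_N$. It remains to show that $\mathfrak b\in\mathcal C(C)$.

{\it Step 2. The coefficients.} Fix $(\sigma,S)$. Among the edges belonging to it, let $x$ be the sum of those that are not free. Let $y$ be the sum of the free ones that were kept, and $z$ the sum of the discarded ones. Then
\begin{equation}\label{Eq: relation}
x+y+z\in B_S .
\end{equation}
Split $x+y$ according to the labels at the cells of $\sigma$. It suffices to show that each part is a cycle which bounds in the corresponding $X_{\mathsf c,\lambda}$ for every finite $\mathsf c\in\sigma$. At the other cells it then bounds automatically.

{\it Case 1. $S$ is a sphere.} Every free edge lies in $B_S$, so all are discarded. By \eqref{Eq: relation}, $x$ is light. It lies in $E_{\mathsf c}$, and hence bounds in $X_{\mathsf c,0}$.

{\it Case 2. $S$ has genus at least two.} All labels at the cells of $\sigma$ vanish. Each discarded edge is a light cycle in $E_{\mathsf c}$, and $B_S\subset B(X_{\mathsf c})$. So $x+y$ bounds in $X_{\mathsf c,0}$, by \eqref{Eq: relation}.

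{\it Case 3. $S$ is a torus.} By Proposition \ref{Prop: clean}(5), the free edges that do not lie in $B_S$ are all congruent modulo $B_S$. Thus $z$ is congruent to $0$ or to a single discarded edge, and $x+y$ is light. Moreover the kept free edges all have the same labels at the cells of $\sigma$.

If these labels vanish, or if there is no such edge, then $x+y$ is a light cycle in each $E_{\mathsf c}$, and we are done. Otherwise the label is nonzero at some finite $\mathsf c'\in\sigma$. By \eqref{Eq: relation}, $y+z\in E_{\mathsf c'}$, so $y+z$ is not congruent to a kept edge. Hence $y+z\in B_S$. It follows that $x$ and $y$ are separately light. For each finite $\mathsf c\in\sigma$, with label $\lambda$, they lie in $E_{\mathsf c}$ and $E_{\mathsf c}+\langle\lambda\rangle$ respectively. So they bound in $X_{\mathsf c,0}$ and $X_{\mathsf c,\lambda}$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: main} and Corollary \ref{Cor: waist}}
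For a point $x$ in a zero-dimensional $N_\rho$, let $h(x)$ be the segment from $\pi(x)$ to $\pi'(x)$. Consider
$$\sum_{|\sigma|=n}\sigma\otimes\big(\pi_\#N_\sigma+\pi'_\#N_\sigma+h(\partial N_\sigma)\big).$$
Each coefficient is a cycle in the base of the cone $K_{\mathsf c}$, for every $\mathsf c\in\sigma$. So this is a chain in $\mathcal C(C)$. It shows that $\mathfrak o_N$ is homologous to $\sum\rho\otimes\partial\pi'_\#N_\rho$.

The coefficients of the last cycle bound in the carrier of the vertex $i$ for every $(v,i)\in\rho$, and this carrier is contained in $X_{(v,i),0}$. By the prism homotopy we may therefore replace each vertex $(v,i)$ by $i$. Summed according to this replacement, the chains $\pi'_\#N_\rho$ satisfy the hypotheses of Lemma \ref{Lem: zigzag}. Hence $\mathfrak o$ is homologous to $\mathfrak o_N$.

By Proposition \ref{Prop: selection}, $\mathfrak o$ is a boundary in $\mathcal C(C)$. Lemma \ref{Lem: realize} gives a slicing whose slices have $g_M$-area at most $C$. Since $R(g)\,\mathrm d\mathcal H^2_g=2n\,\mathrm d\mathcal H^2_{g_M}$, this proves Theorem \ref{Thm: main}. Corollary \ref{Cor: waist} follows at once. \qed

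\begin{remark}
Branching does not make small slicings free: every slicing of the unit sphere has a slice of area at least $c(n)$. Suppose all slices are smaller. Cover $Q$, with multiplicity at most $n-1$, by small open sets. By Crofton's formula, the span of $n-1$ random points is unlikely to meet the image of the part of $Y$ over any one of them. By Markov's inequality and induction on dimension, choose a generic point $p_\rho$ for each simplex of the nerve, so that this remains unlikely after conditioning on the points of any flag whose simplices contain that open set. Interpolating the $p_\rho$ gives a map $Y\to Q\to\mathbf S^n$ which is nowhere antipodal to the given map. The given map therefore vanishes on $H_n$, a contradiction.
\end{remark}

\end{document}
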